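\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{claim}[theo]{Claim}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{exam}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\Ptop}{P_{\mathrm{top}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\lh}{\mathsf h}
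\newcommand{\lv}{\mathsf v}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[MME for skew products with fibers of any dimension]{Exponential mixing of
measures of maximal entropy for skew products with fibers of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider skew products that are $C^\infty$ along fibers of arbitrary dimension.
Along a convergent sequence of invariant measures, the loss of fiber Lyapunov
exponents and the loss of fiber entropy are shown to be governed by one invariant
family of subspaces of the unstable bundle of the limit. This contains the
continuity theorems of Marin--Poletti--Veiga for two-dimensional fibers and of
Burguet--Liao--Tong for diffeomorphisms. We deduce strong positive recurrence (SPR)
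from a gap between the entropy and the dimensional entropies. In particular, every
$C^\infty$ diffeomorphism that is entropy-hyperbolic in the sense of Buzzi has
finitely many ergodic measures of maximal entropy, each exponentially mixing up to
a period.
\end{abstract}

\maketitle

\section{Introduction}

The topological entropy $\htop(T)$ of a homeomorphism $T$ of a compact metric space
is the supremum of the entropies $h_\mu(T)$ of its invariant probability measures.
Those which realize the supremum are the \emph{measures of maximal entropy} (MMEs).
Every $C^\infty$ diffeomorphism of a closed manifold has one \cite{New}. One would
like to know when the ergodic MMEs are finite in number, and how fast they mix.

For uniformly hyperbolic systems the answers are classical \cite{Bow}. Buzzi,
Crovisier and Sarig answered both questions for $C^\infty$ surface diffeomorphisms
with positive entropy \cite{BCS1,BCS2,BCS3}; see \cite{Bur2} for finite smoothness
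and \cite{LY} for equilibrium states. In higher dimension positive entropy is not
enough. Marin, Poletti and Veiga \cite{MPV} treated skew products
\[
F\colon M\times N\to M\times N,\qquad F(x,y)=(f(x),g_x(y)),
\]
whose fiber $N$ is a surface. Burguet, Liao and Tong \cite{BLT} treated $C^\infty$
diffeomorphisms $g$ in any dimension $d$ such that
$\htop(g)>\lambda_{\mathrm{sec}}(g)$. Here $\lambda_{\mathrm{sec}}(g)$ is the second
largest of the growth rates $\lim_n\frac1n\log\sup\|\wedge^iDg^n\|$,
$0\le i\le d-1$. For other skew products see \cite{DQ}, and for non-invertible maps
see \cite{DL}.

In this paper the fiber has any dimension $d$, and no bound on the derivative is
assumed. Let $h^i(F\mid\pi)$ be the entropy carried by smooth $i$-dimensional disks
in the fibers. This is a fibered version of the dimensional entropy of Buzzi
\cite{Buz}; see Section~\ref{ss.entropy}. For $d\ge2$ put
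\[
\Gamma(F\mid\pi)=\min_{1\le k\le d-1}
\max\bigl\{h^{k-1}(F\mid\pi),\;h^{d-k-1}(F^{-1}\mid\pi)\bigr\}.
\]

\begin{theo}\label{t.skew}
Let $M$ and $N$ be closed manifolds with $\dim N\ge 2$. Let $F$ be a $C^{1+}$ skew
product diffeomorphism of $M\times N$, of class $C^\infty$ along the fibers, over an
Anosov diffeomorphism $f$. If
\[
\htop(F)>\htop(f)+\Gamma(F\mid\pi),
\]
then the set of ergodic MMEs of $F$ is finite and non-empty. For H\"older
observables, each of them is exponentially mixing up to a period and satisfies the
large deviation property and the almost sure invariance principle.
\end{theo}

Points carry no entropy, so $\Gamma(F\mid\pi)=0$ when $N$ is a surface. That case is
Theorem~1.1 of \cite{MPV}. The inequality has to be strict: the product of $f$, a
linear Anosov map of $\mathbb T^2$ and the identity of the circle satisfies
equality, and has infinitely many ergodic MMEs.

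A diffeomorphism $g$ is a skew product over a point, and we then write $h^i(g)$ and
$\Gamma(g)$. The condition $\htop(g)>\Gamma(g)$ is the \emph{entropy-hyperbolicity}
of \cite{Buz}, proposed there as the counterpart in any dimension of positive
entropy on surfaces. (It differs from the condition on exponents called (EH) in
\cite{BCS3,MPV}.)

\begin{theo}\label{t.diffeo}
The conclusions of Theorem~\ref{t.skew} hold for every $C^\infty$ diffeomorphism
$g$ of a closed manifold of dimension at least two with $\htop(g)>\Gamma(g)$.
\end{theo}

To our knowledge even the finiteness was not known for this class. One strongly
expanding fixed point can make $\lambda_{\mathrm{sec}}(g)$ arbitrarily large,
whereas $\Gamma(g)$ only counts orbits. For instance, Theorem~\ref{t.diffeo} applies
to all $C^\infty$-small perturbations of the product of any two $C^\infty$ surface
diffeomorphisms with positive entropy, and the hypothesis of \cite{BLT} can fail for
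these maps (Example~\ref{ex}).

As in \cite{MPV,BLT}, the statistical properties come from strong positive
recurrence, which was introduced in \cite{BCS3}. Let $T$ be a diffeomorphism of a
closed manifold and $\varphi$ a continuous function, with topological pressure
$\Ptop(T,\varphi)$.

\begin{defn}
Let $\chi,\eps>0$. A non-empty set $\Omega$ is a \emph{$(\chi,\eps)$-Pesin block} if
the tangent space splits as $E^s\oplus E^u$ along the orbits of its points and, for
some $c>0$ and all $z\in\Omega$, $p\in\mathbb Z$, $j\ge0$,
\begin{equation}\label{e.block}
\max\bigl\{\|DT^j|_{E^s(T^pz)}\|,\ \|DT^{-j}|_{E^u(T^pz)}\|\bigr\}
\le c\,e^{-\chi j+\eps|p|}.
\end{equation}
\end{defn}

\begin{defn}
The map $T$ is \emph{SPR for $\varphi$} if some $\chi>0$ has the following property.
For every $\eps>0$ there are a Borel $(\chi,\eps)$-Pesin block $\Omega$ and $\tau>0$
such that $\mu(\Omega)>\tau$ for every ergodic $\mu$ with
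$h_\mu(T)+\int\varphi\,d\mu>\Ptop(T,\varphi)-\tau$.
\end{defn}

By \cite[Theorems C and E]{BCS3}, a $C^{1+}$ diffeomorphism with positive entropy
that is SPR for $\varphi=0$ satisfies the conclusions of Theorem~\ref{t.skew}.
Exponential mixing up to a period means that, for some $p\ge1$, correlations of
H\"older functions decay exponentially for each ergodic component of $(T^p,\mu)$.
For the consequences for H\"older potentials see \cite[Theorem G]{BCS3}. Thus
Theorems~\ref{t.skew} and~\ref{t.diffeo} follow from the case $\varphi=0$ of the
next statement.

\begin{ltheorem}\label{t.A}
Let $F$ be a $C^{1+}$ skew product diffeomorphism of $M\times N$, of class
$C^\infty$ along the fibers, with $\dim N\ge2$. Assume that $f$ is Anosov or that
$M$ is a point. Then $F$ is SPR for every continuous $\varphi$ such that
\[
\Ptop(F,\varphi)-\max\varphi>\htop(f)+\Gamma(F\mid\pi).
\]
\end{ltheorem}

The base need not be uniformly hyperbolic. Write $\htop(F\mid\pi)$ for the supremum
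of the topological entropies of the fibers.

\begin{ltheorem}\label{t.B}
Let $M$ and $N$ be closed manifolds of dimension at least two, and let $F$ be a
$C^\infty$ skew product diffeomorphism of $M\times N$. Then $F$ is SPR for every
continuous $\varphi$ such that
\[
\Ptop(F,\varphi)-\max\varphi>
\max\bigl\{\htop(f)+\Gamma(F\mid\pi),\ \Gamma(f)+\htop(F\mid\pi)\bigr\}.
\]
\end{ltheorem}

For two surfaces and $\varphi=0$ this is Theorem~B of \cite{MPV}.

Both theorems rest on Theorem~\ref{t.C}, stated in the next section, which describes
the limits of exponents and entropy with no assumption of ergodicity, hyperbolicity
or entropy gap. The plan of lifting the measures to a bundle and bounding the
entropy by Yomdin theory is that of \cite{BCS2}. We add two ingredients. In
Sections~\ref{s.bundle} and~\ref{s.exponents}, the neutral blocks of \cite{BCS2} are
replaced by a convex set, made of the unstable vectors whose backward orbit stays in
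the unit ball. In Sections~\ref{s.rep} and~\ref{s.entropy} we use Yomdin charts of
full dimension, whose derivatives are asymptotically confined to this set. Where the
set collapses, the orbit passes through near-critical values of the charts, and such
values lie close to a small number of disks of lower dimension. Unstable manifolds
are not used.

\section{Preliminaries and statement of Theorem~\ref{t.C}}

Until Section~\ref{s.spr}, $M$ is a compact metric space and $N$ is a closed manifold
of dimension $d\ge1$. We embed $N$ smoothly in a Euclidean space $\EE$, and use the
induced Riemannian metric and the distance of $\EE$. Let $B$ be the closed unit ball
of $\EE$, let $X=M\times N$, and let $\pi\colon X\to M$ be the projection. Invariant
measures are probability measures.

\subsection{Skew products}
A \emph{skew product} is a map $F(x,y)=(f(x),g_x(y))$, where $f$ is a homeomorphism
and $x\mapsto g_x\in\operatorname{Diff}^\infty(N)$ is continuous. This is what
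``$C^\infty$ along the fibers'' means above. For $z=(x,y)$ and $j\in\mathbb Z$ we
write
\[
F^j(z)=(f^j(x),g^j_x(y)),\qquad T_z=T_yN\subset\EE,\qquad A^j(z)=D_yg^j_x,
\qquad A=A^1 .
\]
We write $F_n\to F$ if $f_n\to f$ uniformly and $g_{n,x}\to g_x$ in every $C^r$
topology, uniformly in $x$. Then $F_n^j\to F^j$ for each $j\in\mathbb Z$. The fiber
derivatives of $F_n$ are denoted by $A_n^j$.

\subsection{Lyapunov exponents}
At almost every point of an invariant measure $\mu$ we have the Oseledets splitting
$T_z=\bigoplus_\chi E_\chi(z)$ of the cocycle $A$, and the \emph{fiber exponents}
$\lambda^c_1(z)\ge\dots\ge\lambda^c_d(z)$. Put
\[
E^u(z)=\bigoplus_{\chi>0}E_\chi(z),\qquad
\Lambda^c(F,\mu)=\int\sum_{i=1}^d\max\{\lambda^c_i,0\}\,d\mu .
\]
The \emph{Grassmann bundle} $\wh X$ is the compact space of pairs $(z,V)$, where $V$
is a linear subspace of $T_z$ of any dimension. It carries the homeomorphism
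$\wh F(z,V)=(F(z),A(z)V)$. For every $\wh F$-invariant measure the limit
\[
\Lambda(z,V)=\lim_{j\to\infty}\frac1j\log\bigl|\det A^j(z)|_V\bigr|
\]
exists almost everywhere. It is zero when $V=\{0\}$.

\subsection{Fiber entropy and dimensional entropies}\label{ss.entropy}
We regard partitions of $M$ or of $N$ as partitions of $X$, and of any bundle over
$X$. Let $\cB$ be the preimage under $\pi$ of the Borel $\sigma$-algebra of $M$. For
a finite Borel partition $\cP$ of $N$ let $\cP_F^q=\bigvee_{j=1}^qF^{-j}\cP$. The
\emph{fiber entropy} of $\mu$ is
\[
h_\mu(F\mid\pi)=\sup_{\cP}\lim_{q\to\infty}\frac1qH_\mu(\cP_F^q\mid\cB).
\]
We use the following standard facts \cite{AR,LW,Dow}. The supremum may be restricted
to partitions with $\mu(M\times\partial\cP)=0$. For $L\in\mathbb Z$,
\[
h_\mu(F)=h_{\pi_*\mu}(f)+h_\mu(F\mid\pi),\qquad
h_\mu(F^L\mid\pi)=|L|\,h_\mu(F\mid\pi),
\]
and $h_\mu(F\mid\pi)\le\htop(F\mid\pi)<\infty$. Finally, if $h_F(z)$ denotes the
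fiber entropy of the ergodic component of $z$, then
$h_\mu(F\mid\pi)=\int h_F\,d\mu$, and $h_{F^L}=Lh_F$ almost everywhere for $L\ge1$.

Let $I=[0,1]$. For a $C^r$ map $\sigma$ from $I^i$ to a Euclidean space put
$\|\sigma\|_r=\max_{1\le s\le r}\sup\|D^s\sigma\|$. An \emph{$i$-disk} is a $C^r$ map
$I^i\to N$, not necessarily an immersion. A \emph{$(q,\eps)$-Bowen ball over $x$} is
a set of the form
\[
\{y'\in N:\ \|g^j_x(y')-g^j_x(y)\|\le\eps\text{ for }0\le j\le q\}.
\]
Let $\cov^i_r(F,q,\eps)$ be the least integer $k$ such that, for every $x$, the image
of every $i$-disk with $\|\sigma\|_r\le1$ is covered by $k$ such balls.

\begin{defn}
The \emph{$i$-dimensional fiber entropy} of $F$ is the non-increasing limit
$h^i(F\mid\pi)=\lim_{r\to\infty}h^i_r(F\mid\pi)$, where
\[
h^i_r(F\mid\pi)=\lim_{\eps\to0}\limsup_{q\to\infty}\frac1q\log\cov^i_r(F,q,\eps).
\]
\end{defn}

We have $0=h^0\le h^1\le\dots\le h^d<\infty$. As for topological entropy,
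$h^i_r(F^L\mid\pi)=Lh^i_r(F\mid\pi)$ for $L\ge1$. For a $C^\infty$ diffeomorphism
$g$, the number $h^i(g)$ is the supremum of the topological entropies of the images
of $C^\infty$ $i$-disks \cite[Section 5.2]{Buz}.

\subsection{Main results}

\begin{ltheorem}\label{t.C}
Let $F_n\to F$ be skew products, and let $\mu_n$ be $F_n$-invariant measures that
converge weak* to $\mu$. After passing to a subsequence, there is an
$\wh F$-invariant measure $\wh\mu$ projecting to $\mu$ such that $V\subset E^u(z)$
for $\wh\mu$-almost every $(z,V)$, and
\begin{align}
\lim_{n\to\infty}\Lambda^c(F_n,\mu_n)&=\int\Lambda(z,V)\,d\wh\mu,\label{e.C1}\\
\limsup_{n\to\infty}h_{\mu_n}(F_n\mid\pi)&\le
\int\min\bigl\{h_F(z),\ h^{\dim V}(F\mid\pi),\ \Lambda(z,V)\bigr\}\,d\wh\mu .
\label{e.C2}
\end{align}
\end{ltheorem}

\begin{defn}
An ergodic measure $\mu$ with exactly $u$ positive fiber exponents has an
\emph{entropy gap} if $u=0$ or
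\[
h_\mu(F\mid\pi)>\min\bigl\{h^{u-1}(F\mid\pi),\ \lambda^c_1+\dots+\lambda^c_{u-1}\bigr\}.
\]
\end{defn}

\begin{coro}\label{c.main}
Let $F_n\to F$ and $\mu_n\to\mu$ be as in Theorem~\ref{t.C}.
\begin{enumerate}
\item[(a)] $\limsup_nh_{\mu_n}(F_n\mid\pi)\le h_\mu(F\mid\pi)$.
\item[(b)] If $h_{\mu_n}(F_n\mid\pi)\to h_\mu(F\mid\pi)$ and almost every ergodic
component of $\mu$ has an entropy gap, then
$\Lambda^c(F_n,\mu_n)\to\Lambda^c(F,\mu)$.
\item[(c)] If $d\ge2$, every ergodic measure of $F$ with fiber entropy larger than
$\Gamma(F\mid\pi)$ has an entropy gap and no zero fiber exponent.
\end{enumerate}
\end{coro}

\begin{rem}
Let $d=2$, and let the $\mu_n$ be ergodic with fiber entropies tending to a positive
limit. Put $\beta=\wh\mu\{V\ne0\}$, and let $\beta\mu_1$ be the projection of the
restriction of $\wh\mu$ to $\{V\neq0\}$. By \eqref{e.C2},
$\lim h_{\mu_n}(F_n\mid\pi)\le\beta h_{\mu_1}(F\mid\pi)$. If $\lambda_2^c\le0$
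$\mu$-almost everywhere, then $V\ne0$ forces $V=E^u$, and \eqref{e.C1} becomes
$\lim\int\lambda^c_1\,d\mu_n=\beta\int\lambda^c_1\,d\mu_1$. This is Theorem~C of
\cite{MPV}.
\end{rem}

\begin{rem}\label{r.BLT}
Let $\mu$ be ergodic for a $C^\infty$ diffeomorphism $g$, with
$h_\mu(g)>\lambda_{\mathrm{sec}}(g)$. At most one exterior power of degree less than
$d$ grows at a rate $\ge h_\mu(g)$. By Ruelle's inequality for $g^{\pm1}$ we have
$1\le u\le d-1$ and $\lambda_d<0$, and that degree is $u$. Hence
$\lambda_1+\dots+\lambda_{u-1}<h_\mu(g)$ and $\lambda_{u+1}<0$, so $\mu$ is
hyperbolic and has an entropy gap. Therefore Corollary~\ref{c.main}(b) contains
\cite[Theorem~A]{BLT}, and Theorem~\ref{t.general} below contains the SPR statement
\cite[Theorem~B(1)]{BLT}.
\end{rem}

\section{The fiber bundle of convex sets}\label{s.bundle}

We start with a standard fact, which only needs the cocycle to be continuous.

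\begin{lemma}\label{l.split}
For every $\wh F$-invariant measure, almost every $(z,W)$ satisfies
\[
W=\bigoplus_\chi\bigl(W\cap E_\chi(z)\bigr),\qquad
\Lambda(z,W)=\sum_\chi\chi\dim\bigl(W\cap E_\chi(z)\bigr).
\]
\end{lemma}

\begin{proof}
Apply the two-sided Oseledets theorem to the cocycle $A(z)|_W$ over $\wh F$. A vector
with exponent $\chi$ in both time directions belongs to $E_\chi(z)$.
\end{proof}

Let $\wt X$ be the space of pairs $(z,K)$, where $K\subset T_z\cap B$ is non-empty,
compact, convex and symmetric about $0$. With the Hausdorff distance on the sets $K$,
it is a compact metric space. Define
\[
\wt F(z,K)=\bigl(F(z),\ A(z)K\cap B\bigr).
\]
If two compact convex sets containing $0$ are at distance $\delta$, their
intersections with $B$ are at distance at most $2\delta$. Hence $\wt F$ is
continuous, and $F_n\to F$ implies that $\wt F_n\to\wt F$ uniformly.

The set $K$ is a neighborhood of $0$ in its span, so $(z,K)\mapsto(z,\spn K)$
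semiconjugates $\wt F$ to $\wh F$. For Oseledets regular $z$ put
\[
V=V(z,K)=\spn K\cap E^u(z).
\]
The Borel map $(z,K)\mapsto(z,V)$ sends $\wt F$-invariant measures to
$\wh F$-invariant measures. For an $\wt F$-invariant measure, almost every $(z,K)$
lies in $\bigcap_j\wt F^j(\wt X)$, and so the vectors of $K$ have bounded backward
orbits. By Lemma~\ref{l.split},
\begin{equation}\label{e.WV}
\Lambda(z,\spn K)=\Lambda(z,V)\quad\text{almost everywhere.}
\end{equation}

\begin{defn}
For regular $z$ let
\[
K_F(z)=\{v\in E^u(z):\ \|A^{-j}(z)v\|\le1\text{ for all }j\ge0\}.
\]
The \emph{convex lift} of an $F$-invariant measure $\mu$ is $\mu^F=(\id,K_F)_*\mu$.
\end{defn}

The set $K_F(z)$ spans $E^u(z)$, and $K_F(F(z))=A(z)K_F(z)\cap B$. Thus $\mu^F$ is
$\wt F$-invariant. If $F_n\to F$, every accumulation point of convex lifts
$\mu_n^{F_n}$ is $\wt F$-invariant.

\begin{lemma}\label{l.power}
Suppose that $F_n\to F$ and $\mu_n^{F_n}\to\wt\mu$, and let $L\ge1$. Every
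accumulation point of the convex lifts of $\mu_n$ with respect to $F_n^L$ has the
same image as $\wt\mu$ under $(z,K)\mapsto(z,\spn K)$.
\end{lemma}

\begin{proof}
Let $c$ bound $\|A_n^{-j}\|$ for all $n$ and $0\le j<L$. Then
$K_{F_n}\subset K_{F_n^L}\subset cK_{F_n}$. Every accumulation point of
$(\id,K_{F_n},K_{F_n^L})_*\mu_n$ is therefore carried by the closed set of triples
$(z,K,K')$ with $K\subset K'\subset cK$. On this set $\spn K=\spn K'$.
\end{proof}

\section{The limit of the fiber exponents}\label{s.exponents}

Let $K$ be a compact symmetric convex set of dimension at most $d$ in a Euclidean
space. Let $\vol K$ be its volume in $\spn K$, with $\vol\{0\}=1$, and put
\[
J(K)=\max\{\|v_1\wedge\dots\wedge v_i\|:\ 0\le i\le d,\ v_1,\dots,v_i\in K\}.
\]
The empty product has norm $1$. The function $J$ is continuous and monotone, and
$J(aK)\le a^dJ(K)$ for $a\ge1$.

For an ellipsoid with semi-axes $a_i$ we have $J=\prod\max\{a_i,1\}$. Its
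intersection with the unit ball lies between the ellipsoid with semi-axes
$\min\{a_i,1\}$ and $\sqrt2$ times the latter. By John's theorem, every $K$ lies
between an ellipsoid and $\sqrt d$ times that ellipsoid. Hence
\begin{equation}\label{e.John}
\Bigl|\log J(K)-\log\frac{\vol K}{\vol\{v\in K:\|v\|\le1\}}\Bigr|\le c_d,
\end{equation}
where $c_d$ depends only on $d$. For $L\ge1$ define
\[
\Phi_L(z)v=(v,A(z)v,\dots,A^L(z)v)\in\EE^{L+1},\qquad
\Theta_{F,L}(z,K)=\log J(\Phi_L(z)K).
\]
The function $\Theta_{F,L}$ is continuous on $\wt X$, and
$\Theta_{F_n,L}\to\Theta_{F,L}$ uniformly if $F_n\to F$.

\begin{lemma}\label{l.Theta}
For every $\wt F$-invariant measure $m$ and every $L\ge1$,
\[
\Bigl|\int\Theta_{F,L}\,dm-L\int\Lambda(z,V)\,dm\Bigr|\le c_d+d\log(L+1).
\]
\end{lemma}

\begin{proof}
Put
\[
K_L=\{v\in K:\|A^j(z)v\|\le1\text{ for }0\le j\le L\},\qquad
K'=\{v\in K:\|\Phi_L(z)v\|\le1\}.
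\]
Then $K'\subset K_L\subset\sqrt{L+1}\,K'$. The injective linear map $\Phi_L(z)$
preserves ratios of volumes, so \eqref{e.John} gives
\[
\bigl|\Theta_{F,L}(z,K)-\log(\vol K/\vol K_L)\bigr|\le c_d+d\log(L+1).
\]
We have $\wt F^L(z,K)=(F^L(z),A^L(z)K_L)$. In terms of the finite Borel function
$w(z,K)=\log\vol K$, this yields
\[
\log(\vol K/\vol K_L)=\log\bigl|\det A^L(z)|_{\spn K}\bigr|+w-w\circ\wt F^L .
\]
In particular $w-w\circ\wt F^L$ is bounded. Truncating $w$ and using dominated
convergence, we see that its integral is zero. By the ergodic theorem and
\eqref{e.WV}, the determinant term has integral $L\int\Lambda(z,V)\,dm$.
\end{proof}

\begin{prop}\label{p.exponents}
If $F_n\to F$ and $\mu_n^{F_n}\to\wt\mu$, then
$\Lambda^c(F_n,\mu_n)\to\int\Lambda(z,V)\,d\wt\mu$.
\end{prop}

\begin{proof}
For $(F_n,\mu_n^{F_n})$ the integral of $\Lambda(z,V)$ equals $\Lambda^c(F_n,\mu_n)$.
Apply Lemma~\ref{l.Theta} to this pair and to $(F,\wt\mu)$. Since
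$\int\Theta_{F_n,L}\,d\mu_n^{F_n}\to\int\Theta_{F,L}\,d\wt\mu$, we get
\[
\limsup_n\Bigl|\Lambda^c(F_n,\mu_n)-\int\Lambda(z,V)\,d\wt\mu\Bigr|
\le\frac2L\bigl(c_d+d\log(L+1)\bigr).
\]
Now let $L\to\infty$.
\end{proof}

\section{Reparametrizations and near-critical values}\label{s.rep}

In this section and the next, an integer $r\ge2$ is fixed. The letter $C$ denotes
constants that depend only on $r$ and on $N\subset\EE$, and \emph{never on the
dynamics}. The singular values of a linear map on $\mathbb R^d$ are
$s_1\ge\dots\ge s_d$, and $s_{d+1}=0$. Let $\pr$ be the nearest point projection from
a fixed tubular neighborhood onto $N$.

\subsection{Semi-algebraic tools}
The complexity of a semi-algebraic set is bounded when the number of variables, the
number of defining polynomials and their degrees are bounded. The coefficients are
arbitrary. Sets defined from sets of bounded complexity by a fixed first order
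formula have bounded complexity. If $Y$ is semi-algebraic with $\dim Y\le p$, then
$\overline Y\setminus Y$ has dimension less than $p$, and so does the set of points
of $Y$ near which $Y$ is not a $C^1$ submanifold of dimension $p$. See \cite{BCR}. We
also need two theorems.

\begin{theo}[Algebraic lemma, \cite{Yom2,Gro,Bur1,BN}]\label{t.alg}
A compact semi-algebraic subset of a unit cube, of dimension at most $i$, is the
union of the images of finitely many $C^r$ maps $\psi$ defined on $I^i$ with
$\|\psi\|_r\le1$. Their number is bounded in terms of $r$ and the complexity.
\end{theo}

The version for closed cubes follows from the version for open cubes with $r+1$ in
place of $r$.

\begin{theo}[Quantitative Sard theorem, {\cite{Yom1}, \cite[Chapter 7]{YC}}]
\label{t.sard}
Let $Q\colon\mathbb R^d\to\EE$ be a polynomial map of degree at most $r$, and let
$b_1\ge\dots\ge b_d\ge1$. The image under $Q$ of
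\[
\{t\in I^d:\ s_i(DQ(t))\le b_i\text{ for }1\le i\le d\}
\]
is covered by $Cb_1\cdots b_d$ balls of radius $1$.
\end{theo}

\subsection{One iterate}
Item (a) below is Yomdin's lemma \cite{Yom2,Gro}, with contracting reparametrizations
as in \cite{Buz}. We recall its proof because item (b) uses the same subdivision.

\begin{lemma}\label{l.yomdin}
Let $R>1$, and let $\mathcal G$ be a $C^r$-bounded family of maps $g\colon N\to N$
with $\|Dg\|\le R$. For every small enough $\eps\in(0,1)$, the following holds for
all $g\in\mathcal G$ and all $i$-disks $\sigma$ with $i\le d$ and
$\|\sigma\|_r\le\eps$.
\begin{enumerate}
\item[(a)] If $P\subset N$ has diameter at most $2\eps$, then
$(g\circ\sigma)^{-1}(P)$ is covered by the images of at most $CR^{d/r}$ maps
$\psi\colon I^i\to I^i$ of class $C^r$ with $\|D\psi\|\le\frac12$ and
$\|g\circ\sigma\circ\psi\|_r\le\eps$.
\item[(b)] Let $i=d$. Define the \emph{type} $(a_1,\dots,a_d)$ of $t\in I^d$ by
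\[
a_k=\bigl\lceil\log^+s_k\bigl(\eps^{-1}D(g\circ\sigma)(t)\bigr)\bigr\rceil .
\]
There are at most $(2+\log R)^d$ possible types. The image under $g\circ\sigma$ of
the points of one type is covered by $CR^{d/r}e^{a_1+\dots+a_d}$ balls of radius
$\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $1\le s\le r$ the chain rule gives
$D^s(g\circ\sigma)=D(g\circ\pr)\,D^s\sigma+O(\eps^2)$, uniformly on $\mathcal G$. So
$\|g\circ\sigma\|_r\le2R\eps$ if $\eps$ is small. Divide $I^i$ into
$\lceil(2R)^{1/r}\rceil^i\le CR^{d/r}$ equal cubes. Let $u$ be the restriction of
$\eps^{-1}g\circ\sigma$ to one of them, reparametrized affinely by $I^i$. Then
$\|D^ru\|\le1$. The Taylor polynomial $Q$ of $u$ of degree $r-1$ therefore satisfies
$\sup\|u-Q\|\le C$ and $\|u-Q\|_r\le C$.

For (a), fix $b\in\eps^{-1}P$. The set $\Sigma=\{t\in I^i:\|Q(t)-b\|\le C+2\}$
contains $u^{-1}(\eps^{-1}P)$. Apply Theorem~\ref{t.alg} to the graph of $Q-b$ over
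$\Sigma$, after a bounded rescaling. This covers $\Sigma$ by at most $C$ maps
$\psi\colon I^i\to\Sigma$ with $\|\psi\|_r\le C$ and $\|Q\circ\psi\|_r\le C$. Hence
$\|u\circ\psi\|_r\le C$, and a further bounded subdivision gives (a).

For (b), note that $0\le a_k\le\lceil\log R\rceil$. At the points of the given type
we have $s_k(DQ)\le s_k(Du)+C\le(1+C)e^{a_k}$. Apply Theorem~\ref{t.sard} and use
$\sup\|u-Q\|\le C$.
\end{proof}

\subsection{Near-critical values}
The next lemma is what brings the dimensional entropies into play. It is essential
that the exponent in $\delta^d$ does not depend on $r$.

\begin{lemma}\label{l.flat}
Let $0\le i\le d$ and $0<\delta<1/C$, and let $\sigma$ be a $d$-disk with
$\|\sigma\|_r\le1$. There are at most $C\delta^{-d^2/r}$ $i$-disks $\tau$ with
$\|\tau\|_r\le1$ such that every point of
\[
\sigma\bigl(\{t\in I^d:\ s_{i+1}(D\sigma(t))\le\delta^d\}\bigr)
\]
is within distance $C\delta$ of the image of one of them.
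\end{lemma}

\begin{proof}
For $i=d$ take $\tau=\sigma$. Let $i<d$ and $\eta=\delta^d$. Divide $I^d$ into
$\lceil\eta^{-1/r}\rceil^d\le C\delta^{-d^2/r}$ equal cubes. It suffices to find $C$
disks for each of them. Let $u$ be the restriction of $\sigma$ to such a cube,
reparametrized by $I^d$, and let $Q$ be its Taylor polynomial of degree $r-1$. Since
$\|D^ru\|\le\eta$, the maps $u$ and $Q$ are $C\eta$-close in the $C^1$ norm. So the
points to be approximated are within $C\eta$ of the compact semi-algebraic set
\[
Y_d=Q\bigl(\{t\in I^d:\ s_{i+1}(DQ(t))\le C\eta\}\bigr).
\]
This set has bounded complexity and dimension at most $d$, and it lies within $C\eta$
of $N$. As $\|DQ\|\le C$ on $I^d$, Theorem~\ref{t.sard} applied to $Q/\eta$ covers
$Y_d$ by $C\eta^{-i}$ balls of radius $\eta$. If $i<p\le d$ and
$\Pi\colon\EE\to\mathbb R^p$ is a coordinate projection, the volume of $\Pi(Y_d)$ is
thus at most $C\eta^{p-i}\le C\delta^p$. Consequently there is $\rho\le C\delta$ such
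that
\begin{equation}\label{e.noball}
\Pi(Y_d)\text{ contains no ball of radius }\rho .
\end{equation}

We construct compact semi-algebraic sets $Y_d\supset Y_{d-1}\supset\dots\supset Y_i$
of bounded complexity, with $\dim Y_p\le p$ and with $Y_p$ contained in the
$C\rho$-neighborhood of $Y_{p-1}$. Suppose that $Y_p$ is given and $p>i$. Let
$Y_p^\circ$ be the set of its points near which it is a $C^1$ submanifold of
dimension $p$. Put $c=2^{-\dim\EE}$ and, for each coordinate projection $\Pi$ onto
$\mathbb R^p$,
\[
O_\Pi=\bigl\{y\in Y_p^\circ:\ \bigl|\det\Pi|_{T_yY_p}\bigr|>c\bigr\}.
\]
These sets are open in $Y_p$, and they cover $Y_p^\circ$ by the Cauchy--Binet
formula. The set
\[
Y_{p-1}=(Y_p\setminus Y_p^\circ)\cup\bigcup_\Pi(\overline{O_\Pi}\setminus O_\Pi)
\]
is compact, has bounded complexity and has dimension less than $p$.

Let $y\in O_\Pi$. By \eqref{e.noball} there is $w\notin\Pi(Y_p)$ with
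$\|w-\Pi(y)\|\le\rho$. On $O_\Pi$ the map $\Pi$ is a local diffeomorphism whose local
inverses have derivative at most $1/c$. Lift the segment from $\Pi(y)$ to $w$ to
$O_\Pi$, starting at $y$, as far as possible. The lift has length at most $\rho/c$,
so it has an endpoint in $\overline{O_\Pi}\subset Y_p$. This endpoint does not
project to $w$, and by maximality it is not in $O_\Pi$. Hence
$\dist(y,Y_{p-1})\le\rho/c$, which completes the construction.

Finally, parametrize $Y_i$ by Theorem~\ref{t.alg}, compose with $\pr$, and make a
bounded subdivision. This gives the required $i$-disks.
\end{proof}

\section{Reparametrizations and entropy}\label{s.entropy}

We now prove \eqref{e.C2} up to an error term, which will disappear on passing to
iterates.

\begin{prop}\label{p.entropy}
Suppose that $F_n\to F$ and $\wt\mu_n:=\mu_n^{F_n}\to\wt\mu$. Let
$R>\max\{1,\sup\|A\|\}$. Then
\[
\limsup_nh_{\mu_n}(F_n\mid\pi)\le
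\int\min\bigl\{h_F(z),\,h_r^{\dim V}(F\mid\pi),\,\Lambda(z,V)\bigr\}\,d\wt\mu+\cE,
\]
where $\cE=\frac{2d^2}r\log R+d\log(2+\log R)+C$.
\end{prop}

The proof occupies the rest of the section. The constant $C$ in $\cE$ may increase
from line to line. Let $\mu=\lim\mu_n$. We may assume that $\|A_n\|\le R$ for all
$n$. Fix $\eps$ as in Lemma~\ref{l.yomdin} for the family $\{g_{n,x}\}$. Let $\cP$ be
the partition of $N$ induced by a grid of cubes of diameter $\eps$ in $\EE$,
translated so that $\mu(M\times\partial\cP)=0$. A ball of radius $3\eps$ meets at
most $C$ atoms of $\cP$. By a \emph{chart} we mean a $d$-disk with
$\|\sigma\|_r\le\eps$. Fix a finite ordered family of charts covering $N$.

\subsection{Charts along an orbit}
Fix $n$ and $x\in M$. Let $\PP$ be the conditional measure of $\mu_n$ on the fiber of
$x$. For $y\in N$ write $z_j=(x_j,y_j)=F_n^j(x,y)$. We attach to $y$ charts
$\sigma_j$ and points $t_j\in I^d$ with $\sigma_j(t_j)=y_j$.

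Let $\sigma_0$ be the first chart of the fixed family whose image contains $y$, and
let $t_0$ be the lexicographically smallest preimage of $y$. Given $\sigma_j$ and
$t_j$, take the family that Lemma~\ref{l.yomdin}(a) provides for $g_{n,x_j}$,
$\sigma_j$ and the atom $\cP(y_{j+1})$. This family is chosen and ordered once for
each such triple. Let $\psi_j$ be its first member whose image contains $t_j$, let
$t_{j+1}$ be the lexicographically smallest point of $\psi_j^{-1}(t_j)$, and put
\[
\sigma_{j+1}=g_{n,x_j}\circ\sigma_j\circ\psi_j .
\]
These objects are Borel functions of $y$. Measurability in $x$ will not be needed.

Let $\cC_j$ be the partition of $N$ according to the value of
$(\sigma_0,\psi_0,\dots,\psi_{j-1})$. The chart $\sigma_j$ is constant on its atoms,
and
\begin{equation}\label{e.children}
\cC_j(y)\text{ and }\cP(y_{j+1})\text{ leave at most }CR^{d/r}
\text{ possibilities for }\cC_{j+1}(y).
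\end{equation}
In particular $\#\cC_j$ is bounded independently of $x$. For $0\le l\le j$ we have
$g^{-l}_{n,x_j}\circ\sigma_j=\sigma_{j-l}\circ\psi_{j-l}\circ\dots\circ\psi_{j-1}$,
and so
\begin{equation}\label{e.back}
\|D(g^{-l}_{n,x_j}\circ\sigma_j)\|\le\eps2^{-l}.
\end{equation}

This has two consequences. First, the partitions $\cC_m$ capture the fiber entropy.
Let $\cQ$ be a finite partition of $N$ with $\mu_n(M\times\partial\cQ)=0$. When $y$
ranges over an atom of $\cC_m$ and $j\le m$, the point $y_j$ stays in a connected
subset of $N$ of diameter at most $\sqrt d\,2^{j-m}$. If that subset misses
$\partial\cQ$, it lies in one atom of $\cQ$. Hence
\begin{equation}\label{e.capture}
H_\PP(\cQ_{F_n}^m)\le H_\PP(\cC_m)+\log\#\cQ\,
\sum_{j=1}^m\PP\bigl\{\dist(y_j,\partial\cQ)\le\sqrt d\,2^{j-m}\bigr\}.
\end{equation}
By invariance of $\mu_n$, the integral of the last sum with respect to
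$\pi_*\mu_n$ is $o(m)$.

Second, the charts flatten onto $K_{F_n}$. By \eqref{e.back}, the image $S_j$ of the
unit ball of $\mathbb R^d$ under $\eps^{-1}D\sigma_j(t_j)$ satisfies
\begin{equation}\label{e.shape}
S_j\subset\Delta_{n,j}(z_j),\qquad
\Delta_{n,j}(z):=\{v\in T_z:\ \|A_n^{-l}(z)v\|\le2^{-l}\text{ for }0\le l\le j\}.
\end{equation}
At a regular point, a vector with exponentially decaying backward orbit is unstable.
So the compact sets $\Delta_{n,j}(z)$ decrease to a subset of $K_{F_n}(z)$ as
$j\to\infty$. Thus, for fixed $n$,
\begin{equation}\label{e.kappa}
\kappa_j(z):=\max_{v\in\Delta_{n,j}(z)}\dist(v,K_{F_n}(z))\in[0,1]
\quad\text{tends to $0$ $\mu_n$-almost everywhere.}
\end{equation}

\subsection{Choice of the parameters}
Partition $\wt X$, up to a $\wt\mu$-null set, into $\wt F$-invariant Borel sets
$Z_\lh,Z_\lv,Z_0,\dots,Z_d$ lying over regular points, as follows. On $Z_\lh$ the
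minimum in Proposition~\ref{p.entropy} equals $h_F(z)$. On $Z_\lv$ it equals
$\Lambda(z,V)$. On $Z_i$ we have $\dim V=i$ and the minimum equals $h^i_r(F\mid\pi)$.

For a finite measure $m$ of mass $|m|$, we write $H_m=|m|\,H_{m/|m|}$ for entropies
and conditional entropies, and $H_0=0$. For finite partitions these are continuous
functions of the masses of the atoms of their join.

The projection of $\wt\mu|_{Z_\lh}$ to $X$ is $F$-invariant. So we can fix $q$ so
large that
\begin{gather*}
\frac1qH_{\wt\mu|_{Z_\lh}}(\cP_F^q\mid\cB)<\int_{Z_\lh}h_F\,d\wt\mu+1,\\
\frac1q\log\cov^i_r(F,q,\eps)\le h^i_r(F\mid\pi)+1\qquad(0\le i\le d).
\end{gather*}
We also require $C2^{-q}\le\eps$, for a constant $C$ determined in the proof of
Claim~\ref{cl.words}. Then we fix a finite partition $\cA$ of $M$ with
$\pi_*\mu(\partial\cA)=0$, so fine that
\begin{equation}\label{e.A}
\frac1qH_{\wt\mu|_{Z_\lh}}(\cP_F^q\mid\cA)\le\int_{Z_\lh}h_F\,d\wt\mu+1 .
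\end{equation}
Put $\delta=(2R)^{-q}$ and $\theta=\delta^d$.

\begin{claim}\label{cl.words}
Let $n$ be large, let $x'\in M$, and let $\sigma$ be a chart. As $y'$ ranges over
$\sigma(\{s_{i+1}(D\sigma)\le\theta\})$, the word
$\bigl(\cP(g^l_{n,x'}(y'))\bigr)_{1\le l\le q}$ takes at most
\[
\exp\Bigl[q\Bigl(h^i_r(F\mid\pi)+\frac{d^2}r\log R+C\Bigr)\Bigr]
\]
values.
\end{claim}

\begin{proof}
By Lemma~\ref{l.flat}, $y'$ is within $C\delta$ of one of at most
$C\delta^{-d^2/r}\cov^i_r(F,q,\eps)$ Bowen balls for $F$ over $x'$. For $l\le q$ the
map $g^l_{x'}$ is $CR^q$-Lipschitz, so the error $C\delta$ grows to at most
$C2^{-q}\le\eps$. For large $n$, uniformly in $x'$, the maps $g^l_{n,x'}$ and
$g^l_{x'}$ are $\eps$-close for $l\le q$. So $g^l_{n,x'}(y')$ is within $3\eps$ of
the $l$-th iterate of the center of the ball. Each ball thus accounts for at most
$C^q$ words.
\end{proof}

\begin{claim}\label{cl.open}
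For every $(z,K)\in Z_i$ there are a neighborhood $O$ in $\wt X$ and an integer $p$
with the following property. For $n\ge p$ and $(z',K')\in O$, the set
\begin{equation}\label{e.thin}
\{v\in\Delta_{n,p}(z'):\ \dist(v,K')\le1/p\}
\end{equation}
lies within distance $\theta$ of the $i$-dimensional space $V(z,K)$.
\end{claim}

\begin{proof}
Otherwise there are $(z_p,K_p)\to(z,K)$, integers $n_p\ge p$, and vectors $v_p$ in
the corresponding sets \eqref{e.thin} with $\dist(v_p,V(z,K))>\theta$. An
accumulation point $v$ of $(v_p)$ belongs to $K$ and satisfies
$\|A^{-l}(z)v\|\le2^{-l}$ for all $l\ge0$. So $v\in K\cap E^u(z)\subset V(z,K)$, a
contradiction.
\end{proof}

Let $\gamma>0$. Choose compact sets $Z'_a\subset Z_a$, for
$a\in\{\lh,\lv,0,\dots,d\}$, of total measure at least $1-\gamma$. For $a\ne\lh$
choose pairwise disjoint open neighborhoods $U_a$ of $Z'_a$ which miss $Z'_\lh$ and
have $\wt\mu$-null boundaries. Let $U_\lh$ be the complement of their union. Then
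\begin{equation}\label{e.U}
\wt\mu(\partial U_a)=0,\qquad \wt\mu(U_a\mathbin{\triangle}Z_a)\le\gamma
\qquad\text{for all }a.
\end{equation}
The sets \eqref{e.thin} decrease as $p$ grows. By compactness of $Z_i'$, we may
therefore choose the $U_i$ and a single integer $p$ so that, for $n\ge p$ and
$(z',K')\in U_i$, the set \eqref{e.thin} lies within $\theta$ of some $i$-dimensional
subspace of $\EE$.

\subsection{The entropy of a block of length $q$}
Fix $n\ge p$ large enough for Claim~\ref{cl.words}, a typical $x$, and $j\ge p$.
Write $\xi_l=(z_l,K_{F_n}(z_l))$. We give each $y$ a label. The label is $*$ if
$\xi_j\in U_0\cup\dots\cup U_d$ and $\kappa_j(z_j)>1/p$. Otherwise it is the index
$a$ such that $\xi_j\in U_a$. Let $\PP_a$ be the restriction of $\PP$ to the points
with label $a$. Conditioning on the label gives
\begin{equation}\label{e.labels}
H_\PP(\cC_{j+q}\mid\cC_j)\le\log(d+4)+\sum_aH_a,\qquad
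H_a:=H_{\PP_a}(\cC_{j+q}\mid\cC_j).
\end{equation}
Let $\mathcal W_j$ be the partition according to the word
$(\cP(y_{j+1}),\dots,\cP(y_{j+q}))$. By \eqref{e.children},
\begin{equation}\label{e.word}
H_a\le H_{\PP_a}(\mathcal W_j\mid\cC_j)+q\,|\PP_a|\log(CR^{d/r}).
\end{equation}

\smallskip\noindent\emph{The labels $*$ and $\lh$.} Directly from \eqref{e.word},
\begin{align}
H_*&\le q\,(\log\#\cP+\cE)\,\PP\{\kappa_j(z_j)>1/p\},\label{e.star}\\
H_\lh&\le H_{\PP_\lh}(\mathcal W_j)+q\,\cE\,\PP\{\xi_j\in U_\lh\}.\label{e.h}
\end{align}

\smallskip\noindent\emph{The labels $i=0,\dots,d$.} If $y$ has label $i$, then by
\eqref{e.shape} the ellipsoid $S_j$ is contained in the set \eqref{e.thin} with
$(z',K')=\xi_j$. So it lies within $\theta$ of an $i$-dimensional subspace, and
$s_{i+1}(D\sigma_j(t_j))\le\eps\theta\le\theta$. The chart $\sigma_j$ is constant on
the atoms of $\cC_j$. Hence Claim~\ref{cl.words} and \eqref{e.word} give
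\begin{equation}\label{e.i}
H_i\le q\,\bigl(h^i_r(F\mid\pi)+\cE\bigr)\,\PP\{\xi_j\in U_i\}.
\end{equation}

\smallskip\noindent\emph{The label $\lv$.} Here we use
$H_\lv=\sum_{l=j}^{j+q-1}H_{\PP_\lv}(\cC_{l+1}\mid\cC_l)$. Let $(a_1,\dots,a_d)$ be
the type of $t_l$ for $g_{n,x_l}\circ\sigma_l$. Conditioning on the type costs at
most $d\log(2+\log R)$ per unit of mass. By Lemma~\ref{l.yomdin}(b) and
\eqref{e.children}, the type and $\cC_l(y)$ leave at most
$CR^{2d/r}e^{a_1+\dots+a_d}$ possibilities for $\cC_{l+1}(y)$. Moreover,
\[
a_1+\dots+a_d\le d+\log J(A_n(z_l)S_l)\le d+\Theta_{F_n,1}(\xi_l)+dR^d\kappa_l(z_l).
\]
For the second inequality, replace each vector of $S_l$ by a nearest vector of
$K_{F_n}(z_l)$. This changes the norms of the exterior products in the definition of
$J$ by at most $dR^d\kappa_l(z_l)$. Then use that $J\ge1$ and that $J$ does not
increase under the orthogonal projection of $\EE^2$ onto its second factor. We obtain
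\begin{equation}\label{e.v}
H_\lv\le\int_{\{\xi_j\in U_\lv\}}\ \sum_{l=j}^{j+q-1}
\bigl(\Theta_{F_n,1}(\xi_l)+\cE+dR^d\kappa_l(z_l)\bigr)\,d\PP .
\end{equation}

\subsection{End of the proof of Proposition~\ref{p.entropy}}
The right-hand sides of \eqref{e.star}--\eqref{e.v} do not involve the charts and are
measurable in $x$. Since $\mu_n$ and $\cB$ are $F_n$-invariant,
\[
\int H_{\PP_\lh}(\mathcal W_j)\,d\pi_*\mu_n(x)
=H_{\wt\mu_n|_{U_\lh}}(\cP^q_{F_n}\mid\cB)
\le H_{\wt\mu_n|_{U_\lh}}(\cP^q_{F_n}\mid\cA).
\]
Let $m$ be a multiple of $q$. Summing \eqref{e.labels} over the multiples $j$ of $q$
with $p\le j<m$ bounds $H_\PP(\cC_m)$, up to a constant independent of $m$ and $x$.
Insert this and \eqref{e.star}--\eqref{e.v} in \eqref{e.capture}. Then integrate in
$x$, divide by $m$, and let $m\to\infty$ with $n$ fixed. The terms containing
$\kappa$ vanish by \eqref{e.kappa} and the invariance of $\mu_n$. Taking the supremum
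over $\cQ$, we get
\begin{align*}
h_{\mu_n}(F_n\mid\pi)\le{}&\frac1qH_{\wt\mu_n|_{U_\lh}}(\cP^q_{F_n}\mid\cA)
+\int_{U_\lv}\frac1q\sum_{l=0}^{q-1}\Theta_{F_n,1}\circ\wt F_n^l\,d\wt\mu_n\\
&+\sum_{i=0}^dh^i_r(F\mid\pi)\,\wt\mu_n(U_i)+\cE .
\end{align*}

Now let $n\to\infty$. The maps converge uniformly, and the boundaries of the $U_a$,
of $\cA$ and of $\cP$ are null for the invariant measure $\wt\mu$. So the right-hand
side converges to the same expression for $(F,\wt\mu)$. Next let $\gamma\to0$. As $q$
and $\cA$ do not depend on $\gamma$, \eqref{e.U} allows us to replace each $U_a$ by
$Z_a$. The first term is then bounded by \eqref{e.A}. Since $Z_\lv$ is invariant, the
second term equals $\int_{Z_\lv}\Theta_{F,1}\,d\wt\mu$, which is at most
$\int_{Z_\lv}\Lambda(z,V)\,d\wt\mu+C$ by Lemma~\ref{l.Theta}. The proposition follows
from the definition of the sets $Z_a$. \qed

\section{Proof of Theorem~\ref{t.C}}

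Pass to a subsequence along which $\mu_n^{F_n}$ converges to some $\wt\mu$ and
$h_{\mu_n}(F_n\mid\pi)$ converges to some $h$. Let $\wh\mu$ be the image of $\wt\mu$
under $(z,K)\mapsto(z,V(z,K))$. It is $\wh F$-invariant, it projects to $\mu$, and
$V\subset E^u(z)$ almost everywhere. Proposition~\ref{p.exponents} gives
\eqref{e.C1}.

Fix $r\ge2$, $L\ge1$ and $R_0>\max\{1,\sup\|A\|\}$. Apply
Proposition~\ref{p.entropy} to $F_n^L\to F^L$ with $R=R_0^L$, along a further
subsequence on which the convex lifts for $F_n^L$ converge. The bundle $E^u$ is the
same for $F$ and $F^L$. By Lemma~\ref{l.power}, the distribution of $(z,V)$ is again
$\wh\mu$. The three terms of the minimum, and the fiber entropy of $\mu_n$, are all
multiplied by $L$. Therefore
\begin{align*}
h\le{}&\int\min\bigl\{h_F(z),\,h_r^{\dim V}(F\mid\pi),\,\Lambda(z,V)\bigr\}\,d\wh\mu\\
&+\frac{2d^2}r\log R_0+\frac{d\log(2+L\log R_0)+C}L ,
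\end{align*}
where $C$ does not depend on $L$. Letting $L\to\infty$ and then $r\to\infty$ proves
\eqref{e.C2}. \qed

\begin{proof}[Proof of Corollary~\ref{c.main}]
Theorem~\ref{t.C} applies to every subsequence, so in (a) and (b) we may assume that
its conclusions hold for the whole sequence. Item (a) follows from \eqref{e.C2}.

In (b), the convergence of the entropy and \eqref{e.C2} force
\[
h_F(z)\le\min\{h^{\dim V}(F\mid\pi),\Lambda(z,V)\}\qquad\wh\mu\text{-almost everywhere.}
\]
Let $u=\dim E^u(z)$. If $V\ne E^u(z)$, then $\dim V\le u-1$, and
$\Lambda(z,V)\le\lambda^c_1(z)+\dots+\lambda^c_{u-1}(z)$ by Lemma~\ref{l.split}. This
contradicts the entropy gap. So $V=E^u(z)$ almost everywhere, and \eqref{e.C1} gives
(b).

For (c), let $m$ be ergodic with $u$ positive and $s$ negative fiber exponents.
Applying \eqref{e.C2} to constant sequences for $F$ and $F^{-1}$ gives
\[
h_m(F\mid\pi)\le\min\{h^u(F\mid\pi),\ h^s(F^{-1}\mid\pi)\}.
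\]
(For diffeomorphisms this inequality is in \cite{Buz}.) Let $k$ realize the minimum
defining $\Gamma(F\mid\pi)$. If $h_m(F\mid\pi)>\Gamma(F\mid\pi)$, then $u\ge k$ and
$s\ge d-k$. Hence $u=k$, $s=d-k$ and $h_m(F\mid\pi)>h^{u-1}(F\mid\pi)$.
\end{proof}

\section{Proof of Theorems~\ref{t.A} and~\ref{t.B}}\label{s.spr}

\subsection{A criterion for SPR}
Let $T$ be a $C^1$ diffeomorphism of a closed manifold and let $\varphi$ be
continuous. Denote by $\Lambda^+(T,\mu)$ the integral of the sum of the positive
Lyapunov exponents. A measure is \emph{hyperbolic} if almost every point has no zero
exponent. A weak* convergent sequence of ergodic measures $\mu_n$ is
\emph{maximizing} if $h_{\mu_n}(T)+\int\varphi\,d\mu_n\to\Ptop(T,\varphi)$.

The following is a variant of \cite[Theorem 3.1]{BCS3}. We include a proof because we
allow a potential and do not assume a uniform bound on the exponents.

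\begin{prop}\label{p.spr}
Suppose that, for every maximizing sequence $\mu_n\to\mu$, the limit is a hyperbolic
equilibrium state of $\varphi$ and $\Lambda^+(T,\mu_n)\to\Lambda^+(T,\mu)$. Then $T$
is SPR for $\varphi$.
\end{prop}

\begin{proof}
\emph{Step 1: the Oseledets bundles converge.} Let $\mu_n\to\mu$ be maximizing, and
let $\wh m$ be an accumulation point of $(\id,E^u)_*\mu_n$ in the Grassmann bundle.
The function $\log|\det DT|_W|$ is continuous there, so
$\int\Lambda(z,W)\,d\wh m=\Lambda^+(T,\mu)$. As $\mu$ is hyperbolic,
Lemma~\ref{l.split} gives $W=E^u(z)$ almost everywhere. Thus
$(\id,E^u)_*\mu_n\to(\id,E^u)_*\mu$. The integral of the sum of all the exponents
depends continuously on the measure, so the same argument applies to $E^s$. Dimension
is a continuous function on the Grassmann bundle, and $\mu_n$ is ergodic. Hence
$\mu_n$ is hyperbolic for large $n$, and the dimensions of $E^s$ and $E^u$ are
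$\mu$-almost everywhere constant and equal to those for $\mu_n$.

\emph{Step 2: choice of $\chi$.} In the situation of Step 1, choose $L$ such that
$\int\log\|DT^L|_{E^s}\|\,d\mu$ and $\int\log\|DT^{-L}|_{E^u}\|\,d\mu$ are negative
(a zero bundle is ignored). The corresponding integrals for $\mu_n$ converge to
these. By subadditivity, the exponents of $\mu_n$ are bounded away from zero for
large $n$. Every sequence of ergodic equilibrium states has a maximizing subsequence.
So there is $\chi>0$ such that no ergodic equilibrium state has an exponent in
$[-3\chi,3\chi]$. By ergodic decomposition, the same holds at almost every point of
any equilibrium state.

\emph{Step 3: Pesin blocks.} Fix $\eps>0$. Let $\Omega_c$ be the Borel set of regular
points with no zero exponent whose Oseledets splitting satisfies \eqref{e.block} with
constant $c$. If the SPR condition fails for $(\chi,\eps)$, there is a maximizing
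sequence $\mu_n\to\mu$ with $\mu_n(\Omega_c)\to0$ for every $c$.

Let $b=\log\max\{\sup\|DT\|,\sup\|DT^{-1}\|\}$, and choose $\eta>0$ with
$8\eta(b+2\chi)\le\min\{\chi,\eps\}$. By Steps 1 and 2 there is $L$ such that the set
\[
G=\bigl\{z:\ \|DT^L|_{E^s(z)}\|<e^{-2\chi L},\ \|DT^{-L}|_{E^u(z)}\|<e^{-2\chi L}\bigr\}
\]
has $\mu_n(G)>1-\eta$ for large $n$. Indeed, both conditions are open in the
Grassmann bundle. By the maximal ergodic inequality for $T$ and $T^{-1}$, the points
$z$ such that
\[
\#\{0\le l<k:\ T^{\pm l}z\notin G\}\le4\eta k\qquad
\text{for all $k\ge1$ and both signs}
\]
form a set of $\mu_n$-measure at least $1/2$. Take such a point $z$, regular and with
no zero exponent, and let $p\in\mathbb Z$ and $j\ge0$. Cut the time interval
$[p,p+j]$ into blocks of length $L$ and two shorter end pieces, and average over the
$L$ possible positions of the cuts. This gives
\begin{align*}
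\log\|DT^j|_{E^s(T^pz)}\|
&\le2Lb+\frac1L\sum_{l=p}^{p+j-L}\log\|DT^L|_{E^s(T^lz)}\|\\
&\le2Lb-2\chi(j-L)+8\eta(b+2\chi)(|p|+j+1)\\
&\le\log c-\chi j+\eps|p|,
\end{align*}
where $\log c=2L(b+\chi)+\chi$. The estimate for $E^u$ is symmetric. So
$\mu_n(\Omega_c)\ge1/2$ for large $n$, a contradiction.
\end{proof}

\subsection{Skew products}
Theorems~\ref{t.A} and~\ref{t.B} are special cases of the following statement, whose
hypotheses concern only the equilibrium states.

\begin{theo}\label{t.general}
Let $F$ be a $C^{1+}$ skew product diffeomorphism, of class $C^\infty$ along the
fibers, and let $\varphi$ be continuous. Suppose that every ergodic equilibrium state
$m$ of $\varphi$ has an entropy gap and no zero fiber exponent. Suppose also that one
of the following holds:
\begin{enumerate}
\item[(i)] $f$ is Anosov, or $M$ is a point;
\item[(ii)] $f$ is $C^\infty$ and, for every such $m$, the measure $\pi_*m$ is
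hyperbolic and has an entropy gap for $f$, regarded as a skew product over a point.
\end{enumerate}
Then $F$ is SPR for $\varphi$.
\end{theo}

\begin{proof}
Let $\mu_n\to\mu$ be maximizing, so that
\[
h_{\pi_*\mu_n}(f)+h_{\mu_n}(F\mid\pi)+\int\varphi\,d\mu_n\to\Ptop(F,\varphi).
\]
The fiber entropy is upper semicontinuous by Corollary~\ref{c.main}(a). So is the
entropy of $f$, by expansiveness in case (i) and by the same corollary in case (ii).
It follows that $\mu$ is an equilibrium state, and that both entropy terms converge
to their values at $\mu$. Almost every ergodic component of $\mu$ is an equilibrium
state, and the projections of these components form the ergodic decomposition of
$\pi_*\mu$.

Corollary~\ref{c.main}(b) gives $\Lambda^c(F,\mu_n)\to\Lambda^c(F,\mu)$. In case (ii)
it also gives $\Lambda^+(f,\pi_*\mu_n)\to\Lambda^+(f,\pi_*\mu)$. In case (i) this
convergence holds because the unstable Jacobian of $f$ is continuous.

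The tangent bundle of the fibers is $DF$-invariant, and the quotient cocycle is $Df$.
So the Lyapunov spectrum of $F$ is the union, with multiplicities, of the fiber
spectrum and the spectrum of $f$; see also \cite[Section 8]{MPV}. Hence $\mu$ is
hyperbolic and $\Lambda^+(F,\mu_n)\to\Lambda^+(F,\mu)$. Proposition~\ref{p.spr}
applies.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t.A} and~\ref{t.B}]
An ergodic equilibrium state $m$ satisfies $h_m(F)\ge\Ptop(F,\varphi)-\max\varphi$.
In both theorems this gives
\[
h_m(F\mid\pi)\ge h_m(F)-\htop(f)>\Gamma(F\mid\pi).
\]
In Theorem~\ref{t.B} we also have
$h_{\pi_*m}(f)\ge h_m(F)-\htop(F\mid\pi)>\Gamma(f)$. By Corollary~\ref{c.main}(c),
the hypotheses of Theorem~\ref{t.general} hold.
\end{proof}

\subsection{Open sets of examples}
For diffeomorphisms, the semicontinuity of $h^i$ used below is due to Buzzi
\cite{Buz}, and we adapt his argument.

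\begin{prop}\label{p.open}
Let $F_n\to F$ be $C^{1+}$ skew product diffeomorphisms which also converge in the
$C^1$ topology. If $F$ satisfies the hypotheses of Theorem~\ref{t.A} with
$\varphi=0$, then so does $F_n$ for large $n$.
\end{prop}

\begin{proof}
We first show that $\limsup_nh^i(F_n\mid\pi)\le h^i(F\mid\pi)$. Fix $r\ge2$, $L\ge1$
and $R_0>\max\{1,\sup\|A\|\}$. Take $\eps$ from Lemma~\ref{l.yomdin} for the fiber
maps of $F_n^L$, $n$ large, with $R=R_0^L$. Choose $q$ with
\[
\cov^i_r(F^L,q,\eps/2)\le e^{q(Lh^i_r(F\mid\pi)+1)} .
\]
For large $n$ the same number bounds $\cov^i_r(F_n^L,q,\eps)$. Let $\sigma$ be an
$i$-disk with $\|\sigma\|_r\le\eps$. Apply Lemma~\ref{l.yomdin}(a) $q$ times along
each Bowen ball of a cover of $\sigma$. This covers $I^i$ by at most
\[
Y=\bigl(CR_0^{Ld/r}e^{Lh^i_r(F\mid\pi)+1}\bigr)^q
\]
reparametrizations, each giving a disk whose $q$-th image again has
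$\|\cdot\|_r\le\eps$. Repeating this $k$ times gives at most $Y^k$ reparametrized
disks whose first $kq$ images have derivative at most $\eps$. At any given scale,
each of them is covered by a number of Bowen balls of length $kq$ that does not
depend on $k$. Hence
\[
h^i(F_n\mid\pi)\le h^i_r(F_n\mid\pi)\le h^i_r(F\mid\pi)+\frac dr\log R_0+\frac CL
\]
for large $n$. Letting $L\to\infty$ and $r\to\infty$ proves the assertion. Applying
it also to the inverses, we get $\limsup_n\Gamma(F_n\mid\pi)\le\Gamma(F\mid\pi)$.

The map $F$ has an ergodic hyperbolic MME. By Katok's theorem \cite{Kat,Gel} it has
horseshoes with entropy arbitrarily close to $\htop(F)$, so
$\liminf_n\htop(F_n)\ge\htop(F)$. Finally, Anosov diffeomorphisms form a $C^1$-open
set on which the topological entropy is locally constant.
\end{proof}

\begin{exam}\label{ex}
Let $g=g_1\times g_2$, where $g_1,g_2$ are $C^\infty$ surface diffeomorphisms with
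positive entropy. A $C^\infty$ curve $\tau=(\tau_1,\tau_2)$ is covered by at most
\[
1+\eps^{-1}\sum_{j=0}^q\bigl(\operatorname{length}(g_1^j\circ\tau_1)
+\operatorname{length}(g_2^j\circ\tau_2)\bigr)
\]
$(q,\eps)$-Bowen balls. By Yomdin's theorem \cite{Yom2}, the exponential growth rate
of the length of $g_k^j\circ\tau_k$ is at most $\htop(g_k)$. The same holds for the
inverses, so
\[
\Gamma(g)\le\max\{h^1(g),h^1(g^{-1})\}\le\max\{\htop(g_1),\htop(g_2)\}<\htop(g).
\]
By Proposition~\ref{p.open}, Theorem~\ref{t.diffeo} applies on a $C^\infty$
neighborhood of $g$. Likewise, for any $C^{1+}$ Anosov diffeomorphism $f$,
Theorem~\ref{t.skew} applies to all skew products close to $f\times g$. Their fibers
have dimension four.

Suppose now that $g_1$ has a repelling fixed point with derivative $e^a\id$. A
modification inside the basin of this point makes $a$ as large as we wish and does
not change the entropy. Once $a>\htop(g)$, we have
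$\lambda_{\mathrm{sec}}(g)\ge a>\htop(g)$. The lower bound on
$\lambda_{\mathrm{sec}}$ is realized on a hyperbolic periodic orbit, and topological
entropy is upper semicontinuous in the $C^\infty$ topology \cite{Yom2,New}. So the
hypothesis of \cite{BLT} fails on a whole neighborhood of $g$.
\end{exam}

\end{document}
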